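\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\OI}{\mathcal{O}_\infty}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hom}{\operatorname{Hom}}
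\newcommand{\id}{\operatorname{id}}
\newcommand{\K}{\operatorname{K}}
\newcommand{\KK}{\operatorname{KK}}
\newcommand{\GW}{\operatorname{GW}}
\newcommand{\oB}{\overline{B}}

\title{A Mather--Thurston theorem for Kirchberg algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\A$ be a Kirchberg algebra, unital or stable and not assumed to satisfy the UCT.
We prove that the natural map $B\Aut(\A)^\delta\to B\Aut(\A)$ is acyclic, where
$\Aut(\A)^\delta$ is the automorphism group with the discrete topology.
The characteristic classes of actions of discrete groups on $\A$ are therefore exactly
the characteristic classes of bundles with fibre $\A$.
It follows that $\Aut(\calO_2)$ and $\Aut(\OI)$ are acyclic groups, that the Schur
multiplier of $\Aut(\calO_n)$ is $\Z/(n-1)\Z$ and is generated by the gauge action,
and that reciprocal Kirchberg algebras have automorphism groups with the same group homology.
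In the course of the proof we establish the analogue of Karoubi's conjecture for
the unitary groups of properly infinite $C^*$-algebras.
\end{abstract}

\tableofcontents

\section{Introduction and Preliminaries}
\subsection{Introduction}

Dadarlat \cite{Da07} computed the homotopy groups of the automorphism group $\Aut(\A)$ of a
Kirchberg algebra $\A$ in terms of $\KK$-theory.
These groups turned out to be strong invariants.
Sogabe \cite{So24} proved that they determine a unital UCT Kirchberg algebra with finitely
generated $\K$-groups up to a single ambiguity, the passage from $\A$ to its reciprocal dual
$\widehat{\A}$.
Matsumoto and Sogabe showed that they classify the simple Cuntz--Krieger algebras $\calO_A$
\cite{MS24}.
In \cite{MS25} they realized $\widehat{\calO}_A$ by generators and relations, and found an isomorphism
$\pi_1(\Aut(\calO_A))\cong\pi_1(\Aut(\widehat{\calO}_A))$ which matches the two gauge actions.
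Related homotopy groups have since been studied in \cite{Kam} and \cite{So26}.

A principal reason for the interest in the topology of $\Aut(\A)$ is the expectation that it
governs group actions on $\A$.
An action of a discrete group $\Gamma$ gives a flat bundle over $B\Gamma$, and hence a map
$B\Gamma\to B\Aut(\A)$.
Izumi \cite{Iz} conjectured that for stable $\A$ this map classifies the outer actions of a
countable torsion-free amenable group.
This was proved by Izumi and Matui \cite{IM} for poly-$\Z$ groups, and in general by
Gabe and Szab\'o \cite{GS}, building on work of Meyer \cite{Me}.
For arbitrary actions of arbitrary discrete groups, the comparison between actions and bundles
is contained in the single map
\begin{equation}\label{eq:eta}
\eta\colon B\Aut(\A)^\delta\longrightarrow B\Aut(\A),
\end{equation}
where $G^\delta$ denotes a topological group $G$ made discrete.
The cohomology of the left-hand side consists of the characteristic classes of actions,
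and that of the right-hand side of the characteristic classes of bundles.

In general $BG^\delta\to BG$ is far from being a homology equivalence.
For a compact connected Lie group it is zero in rational homology of positive degree \cite{Mi}.
It also fails to be a homology equivalence for the automorphism group of the algebra $\calK$ of
compact operators (see Section \ref{sec:examples}).
The celebrated positive case is the theorem of Mather and Thurston on the homeomorphism group of a
closed manifold (\cite{Ma}, \cite{Th}, \cite{Mc}).
Our main result says that all Kirchberg algebras behave in the same way.
We write $\Aut_0(\A)$ for the path component of the identity.

\begin{theorem}[{Theorem \ref{thm:main}}]\label{thm:intro1}
For every Kirchberg algebra $\A$, the map \eqref{eq:eta} is acyclic.
That is, it induces an isomorphism
\[
H_*(\Aut(\A)^\delta;V)\cong H_*(B\Aut(\A);V)
\]
for every $\pi_0(\Aut(\A))$-module $V$.
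Hence $\Aut_0(\A)$ is a perfect group, and $B\Aut(\A)$ is Quillen's plus construction of
$B\Aut(\A)^\delta$ with respect to $\Aut_0(\A)$.
\end{theorem}

Thus every characteristic class of actions on $\A$ comes from a unique characteristic class of bundles.
This is a homological form of Izumi's conjecture in which the groups may have torsion and need not
be amenable, and the actions need not be outer.
To our knowledge the theorem is new even for $\A=\calO_2$, where it says that the abstract group
$\Aut(\calO_2)$ has the homology of a point.

The proof has three parts.
In Sections \ref{sec:corner} and \ref{sec:unitary} we treat unitary groups.

\begin{theorem}[{Theorem \ref{thm:unitary}}]\label{thm:intro2}
The map $BG^\delta\to BG$ is acyclic when $G$ is the infinite unitary group $U_\infty(\B)$ of a
unital properly infinite $C^*$-algebra $\B$, and when $G$ is the unitary group $U(\B)$ of a unital
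purely infinite simple $C^*$-algebra $\B$.
\end{theorem}

For $GL_\infty$ in place of $U_\infty$, this is Karoubi's conjecture, proved by Suslin and Wodzicki
\cite{SW} for stable $C^*$-algebras and extended to properly infinite ones by Corti\~nas and Phillips
\cite{CP}.
Karoubi and Wodzicki \cite{KW} proved its analogue for the isometry groups of hyperbolic forms.
The method of Suslin and Wodzicki depends on triangular matrices, which are not available in
unitary groups.
We compare definite with indefinite forms, and show that the difference is described by an open
condition on Gram matrices.

In Section \ref{sec:stability} we prove a stability theorem for automorphism groups.

\begin{theorem}[{Theorem \ref{thm:stability}}]\label{thm:intro3}
For a stable Kirchberg algebra $\A$, the homomorphism $\alpha\mapsto\alpha\otimes\id$ induces an
isomorphism $H_*(\Aut_0(\A)^\delta)\cong H_*(\Aut_0(\A\otimes\OI)^\delta)$.
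\end{theorem}

The difficulty is that a homology class is carried by a finitely generated subgroup of $\Aut_0(\A)$
over which we have no control.
We work instead with a complex of generic tuples of automorphisms.
Its stabilizers are again automorphism groups of the same kind, and an induction on the degree
shows that the diagonal $G\to G\times G$ is surjective on the first relative homology group
that could be nonzero. This forces that group to vanish.

Theorem \ref{thm:intro3} allows us to tensor an arbitrary action with an amenable one.
In Section \ref{sec:main} we combine this with the results of Meyer and Gabe--Szab\'o and with
Leary's metric version \cite{Le} of the Kan--Thurston theorem \cite{KT} to prove
Theorem \ref{thm:intro1}.
In Section \ref{sec:reciprocal} we deduce that reciprocality can be read from group homology.

\begin{theorem}[{Theorem \ref{thm:reciprocal}}]
Let $\A,\B$ be unital UCT Kirchberg algebras with finitely generated $\K$-groups, and let
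$\widetilde{\Aut}_0$ denote the universal central extension of the abstract group $\Aut_0$.
\begin{enumerate}
\item $H_n(\Aut(\A)^\delta)\cong H_n(\Aut(\widehat{\A})^\delta)$ for all $n$.
\item $\B$ is isomorphic to $\A$ or to $\widehat{\A}$ if and only if
\[
H_2(\Aut_0(\A)^\delta)\cong H_2(\Aut_0(\B)^\delta),\qquad
H_3(\widetilde{\Aut}_0(\A))\cong H_3(\widetilde{\Aut}_0(\B)).
\]
\end{enumerate}
\end{theorem}

Section \ref{sec:examples} contains examples.

Throughout, a Kirchberg algebra is a separable nuclear purely infinite simple $C^*$-algebra.
The UCT is assumed only where it is stated.
Homology has integer coefficients unless a field $\F$ is indicated.

\subsection{Preliminaries}

For an abstract group $G$, let $EG$ be the simplicial set $[p]\mapsto G^{p+1}$ and put
$BG=G\backslash EG$.
We use the following \emph{cone criterion}.
A nonempty simplicial subset $Z\subset EG$ is contractible if, for any finitely many simplices
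$z^1,\dots,z^r$ of $Z$, there is $g\in G$ such that every $(z^i,g)$ is a simplex of $Z$.

For a topological group $G$, let $G_0$ be the path component of the identity and let $S(G)$ be the
simplicial group $[m]\mapsto C(\Delta^m,G)$.
We take for $BG$ the realization of
\begin{equation}\label{eq:BG}
[m]\longmapsto BC(\Delta^m,G)^\delta.
\end{equation}
It is weakly equivalent to the usual classifying space, and the term $m=0$ gives the map
$\eta_G\colon BG^\delta\to BG$.
The homotopy fibre of $\eta_G$ is $\oB G=G^\delta\backslash S(G)$, so that $\oB G=\oB G_0$.

A space or an abstract group is \emph{acyclic} if it has the homology of a point.
A map of connected spaces is \emph{acyclic} if its homotopy fibre is acyclic.
Equivalently, it induces an isomorphism in homology for all local coefficients on the target.
The target is then the plus construction of the source with respect to the kernel on $\pi_1$,
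which is perfect \cite[Section IV.1]{We}.
We say that $G$ has \emph{property} (MT) if $\eta_G$ is acyclic.

\begin{lemma}\label{lem:MT}
\begin{enumerate}
\item $G$ has \textup{(MT)} if and only if $\eta_{G_0}$ induces an isomorphism on $H_*(-;\F)$ for
every field $\F$.
\item Let $1\to N\to G\to Q\to1$ be an extension of topological groups with continuous local
sections, and suppose that $N$ has \textup{(MT)}.
Then $G$ has \textup{(MT)} if and only if $Q$ has.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) A map is an integral homology equivalence if and only if it is one over every field.
Since $BG_0$ is simply connected, the Serre spectral sequence shows that this holds for
$\eta_{G_0}$ if and only if $\oB G_0$ is acyclic.

(ii) The map $S(G)\to S(Q)$ is surjective with kernel $S(N)$.
Hence $BN\to BG\to BQ$ is a fibre sequence, as is its discrete version.
So $\oB N\to\oB G\to\oB Q$ is a fibre sequence, and its fibre is acyclic.
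\end{proof}

We recall some standard facts (\cite{Cu}, \cite{Ro}, \cite{Bl}).
In a purely infinite simple $C^*$-algebra, every nonzero hereditary subalgebra contains a nonzero
projection, nonzero projections are properly infinite, and two of them are equivalent if they have
the same class in $\K_0$.
In the unital case $U/U_0\cong\K_1$.
A Kirchberg algebra is either unital or stable, and it absorbs $\OI$ tensorially.
If it is stable, its multiplier algebra $M(\A)$ has trivial $\K$-groups and $U(M(\A))$ is
contractible in the strict topology.
In that case the Kirchberg--Phillips uniqueness theorem \cite{Ph} gives
\[
\Aut_0(\A)=\{\alpha\in\Aut(\A)\mid \KK(\alpha)=1\}.
\]

\section{Unitary groups of corners}\label{sec:corner}

In this section we adapt the method by which de la Harpe and McDuff \cite{HM} proved that the unitary
group of an infinite dimensional Hilbert space is acyclic.
We let $\M$ be one of the following algebras:
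\begin{itemize}
\item[(a)] a unital purely infinite simple $C^*$-algebra $\A$,
\item[(b)] the multiplier algebra of a stable Kirchberg algebra $\A$.
\end{itemize}
Call a projection $e\in\M$ \emph{large} if $e\ne0$ in case (a), and if $e\notin\A$ in case (b).
In case (b) the algebra $e\A e$ is then non-unital, hence stable.
The full Hilbert module $e\A$ is therefore isomorphic to the sum of infinitely many copies of itself,
and so to $\A$. Thus $e\sim1$.
In both cases $e\M e$ is of the same type as $\M$, and $e$ dominates a projection $f\sim1$ with
$e-f$ large.

Let $U_0(\M)$ be the kernel of $U(\M)\to\K_1(\M)$.
It is the identity component in case (a), and all of $U(\M)$ in case (b).
If $v$ is a partial isometry such that $1-v^*v$ and $1-vv^*$ are large, then these two projections are
equivalent, so $v$ extends to a unitary.
Multiplying by a suitable unitary of the corner cut down by $1-v^*v$, we can choose the extension in
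$U_0(\M)$.

\begin{lemma}\label{lem:orth}
Given large projections $p_1,\dots,p_r$, there are mutually orthogonal large projections $q_i\le p_i$.
\end{lemma}
\begin{proof}
By treating one pair at a time, it suffices to consider two large projections $p$ and $q$.

Let $e\in\A$ and $f\in\M$ be projections with $e\neq0$.
Say that $e$ is \emph{regular for} $f$ if $fe=0$ or $efe$ is invertible in $e\A e$.
Every nonzero projection $e\in\A$ has a nonzero subprojection which is regular for $f$.
Indeed, if $0<c<\|efe\|$, any nonzero projection $e'$ in the hereditary subalgebra generated by
$(efe-c)_+$ satisfies $e'fe'\ge ce'$.
If $e$ is regular for $f$, then $fe$ has a range projection $r(f,e)\in\A$, and
\[
r(f,e)\le f,\qquad (f-r(f,e))e=0.
\]

In case (a), choose $e\le p$ regular for $q$, and a projection $e'$ with $0\ne e'<e$.
If $qe=0$ we are done.
Otherwise multiplication by $q$ is injective on $e\A$, so that $r(q,e')<r(q,e)\le q$.
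Then $e'$ and $q-r(q,e')$ are the required projections.

In case (b), fix a strictly positive $h\in\A$.
A large projection is equivalent to $1$, hence is a strictly convergent sum of infinitely many nonzero
projections of $\A$.
So it dominates nonzero projections $e\in\A$ with $\|eh\|$ arbitrarily small.
Starting from $P_0=p$ and $Q_0=q$, choose inductively
\begin{align*}
&e_n\le P_{n-1} &&\text{regular for }Q_{n-1},&&\|e_nh\|<2^{-n},\\
&f_n\le Q_{n-1}-r(Q_{n-1},e_n)&&\text{regular for }P_{n-1}-e_n,&&\|f_nh\|<2^{-n},
\end{align*}
and define the large projections
\[
P_n=P_{n-1}-e_n-r(P_{n-1}-e_n,f_n),\qquad Q_n=Q_{n-1}-r(Q_{n-1},e_n)-f_n .
\]
All the $e_n$ and $f_m$ are mutually orthogonal.
The sums $\sum e_n\le p$ and $\sum f_n\le q$ converge strictly but not in norm, so they are large.
\end{proof}

\begin{proposition}\label{prop:corner}
For every large projection $e\in\M$, the inclusion $u\mapsto u+1-e$ induces an isomorphism
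$H_*(U_0(e\M e)^\delta)\cong H_*(U_0(\M)^\delta)$.
\end{proposition}
\begin{proof}
Put $G=U_0(\M)^\delta$ and $G_q=\{u\in G\mid uq=q\}$.
If $1-q$ is large, then $G_q$ is the image of $U_0((1-q)\M(1-q))$.

We first show that the inclusion
\begin{equation}\label{eq:union}
\bigcup_{q\text{ large}}BG_q\subset BG
\end{equation}
is a homotopy equivalence.
The preimage of the union in $EG$ consists of the tuples $(u_0,\dots,u_p)$ with $u_0q=\dots=u_pq$ for
some large $q$.
Consider finitely many such tuples, with first entries $u^{(i)}$ and projections $q_i$.
Applying Lemma \ref{lem:orth} twice, we shrink the $q_i$ so that both $\{q_i\}$ and
$\{u^{(i)}q_iu^{(i)*}\}$ are orthogonal families.
After shrinking once more, the complements of both sums are large.
Then $\sum_iu^{(i)}q_i$ extends to an element of $G$, which agrees with the $i$th tuple on $q_i$.
By the cone criterion the preimage is contractible, which proves the claim.

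For an isometry $s\in\M$ with $1-ss^*$ large, put $\tau_s(u)=sus^*+1-ss^*$.
Two such isometries differ by left multiplication by an element of $G$.
Hence the endomorphism $\tau$ of $H_*(G)$ induced by $\tau_s$ does not depend on $s$.
It is idempotent, because $\tau_s\tau_s=\tau_{s^2}$.

We now prove the proposition in degree $n$ by induction, for all $\M$ and $e$ at once.
The case $n=0$ is trivial.
By \eqref{eq:union}, a class in $H_n(G)$ comes from a finite union
$X=BG_{q_1}\cup\dots\cup BG_{q_r}$.
Shrinking the $q_i$ only enlarges $X$, so we may assume that they are orthogonal and that
$1-\sum q_i$ is large.
The Mayer--Vietoris spectral sequence is then
\[
E^1_{p,j}=\bigoplus_{|I|=p+1}H_j(G_{q_I})\Longrightarrow H_{p+j}(X),\qquad q_I=\sum_{i\in I}q_i .
\]
For $j<n$, the induction hypothesis identifies the $j$th row with the chain complex of a simplex with
constant coefficients $H_j(G)$.
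Hence $E^2_{p,j}=0$ for $p>0$ and $j<n$, and $H_n(X)$ is generated by the images of the $H_n(G_{q_i})$.
Choose $v_i\in q_i\M q_i$ with $v_i^*v_i=q_i$ and $q_i-v_iv_i^*$ large, and put $s_i=v_i+1-q_i$.
Then $G_{q_i}\subset\tau_{s_i}(G)$.
Therefore the idempotent $\tau$ is surjective on $H_n(G)$, so it is the identity.
The same holds for $e\M e$ in place of $\M$.

Finally, choose an isometry $s$ with $ss^*\le e$ and $e-ss^*$ large.
The composites of the inclusion with the homomorphism
$U_0(\M)\ni u\mapsto sus^*+e-ss^*\in U_0(e\M e)$ are $\tau_s$ and $\tau_{se}$.
Both induce the identity on $H_n$.
\end{proof}

\begin{corollary}\label{cor:multiplier}
For a stable Kirchberg algebra $\A$, the group $U(M(\A))^\delta$ is acyclic.
Hence $U(M(\A))$ with the strict topology has \textup{(MT)}.
\end{corollary}
\begin{proof}
Put $G=U(M(\A))^\delta$.
Choose isometries $s_1,s_2$ with $s_1s_1^*+s_2s_2^*=1$, and isometries $t_n$ with $\sum t_nt_n^*=1$
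strictly.
Put $\mu(u,v)=s_1us_1^*+s_2vs_2^*$ and $\rho(u)=\sum t_nut_n^*$.
The homomorphism $u\mapsto\mu(u,\rho(u))$ is conjugate to $\rho$.
Let $n\geq1$ and suppose that $H_j(G)=0$ for $0<j<n$.
Then $H_n(G\times G)=H_n(G)\oplus H_n(G)$, and $\mu_*$ is addition because $\tau$ is the identity.
Hence $x+\rho_*x=\rho_*x$ for all $x\in H_n(G)$, and $H_n(G)=0$.
The last assertion follows since $U(M(\A))$ is contractible.
\end{proof}

\section{Unitary groups of properly infinite $C^*$-algebras}\label{sec:unitary}

For a unital $C^*$-algebra $\B$, put $U_\infty(\B)=\bigcup_nU(M_n(\B))$.
A singular simplex of $U_\infty(\B)$ means a singular simplex of some $U(M_n(\B))$.
The aim of this section is the following theorem.

\begin{theorem}\label{thm:unitary}
\begin{enumerate}
\item If $\B$ is unital and properly infinite, then $U_\infty(\B)$ has \textup{(MT)}.
\item If $\B$ is unital, purely infinite and simple, then $U(\B)$ has \textup{(MT)}.
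\end{enumerate}
\end{theorem}

\subsection{Indefinite forms}

A \emph{form} over $\B$ is a pair $E=(\B^m,h)$ with $h\in M_m(\B)$ self-adjoint and invertible.
We write $\B^{n,q}$ for the form with matrix $\operatorname{diag}(-1_q,1_n)$, and $U_{n,q}(\B)$ for its
isometry group, regarded as a discrete group.
Passing to the union over $n$, and then over $q$, we obtain $U_{\infty,q}(\B)$ and
$U_{\infty,\infty}(\B)$.
The next lemma is a version of the hermitian Karoubi conjecture of \cite{KW}.

\begin{lemma}\label{lem:GW}
Let $\B$ be unital and properly infinite, and put $\B'=C(\Delta^m,\B)$.
The inclusion $\B\to\B'$ induces an isomorphism
$H_*(U_{\infty,\infty}(\B))\cong H_*(U_{\infty,\infty}(\B'))$.
\end{lemma}
\begin{proof}
We use three known results.

First, for a ring $R$ with involution in which $2$ is invertible, there is a natural fibre sequence of
spectra
\[
\K^{\rm alg}(R)_{hC_2}\longrightarrow\GW(R)\longrightarrow L(R).
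\]
Here $\K^{\rm alg}$ is connective algebraic $\K$-theory, the homotopy groups of $L(R)$ are the
projective $L$-groups, and the identity component of $\Omega^\infty\GW(R)$ is the plus construction
on the union of the isometry groups of the free hyperbolic forms
\cite[Theorem 7.6 and Appendix A]{Sch}.
For a $C^*$-algebra this union is $U_{\infty,\infty}$.

Second, algebraic and topological $\K$-groups agree for stable $C^*$-algebras \cite{SW}.
Hence they agree for a unital properly infinite $\B$ \cite{CP}, because a corner embedding
$\B\to\B$ factors through $\B\otimes\calK$.

Third, the projective $L$-groups of a unital complex $C^*$-algebra are naturally isomorphic to its
topological $\K$-groups (see \cite{LN}).

Both $\B$ and $\B'$ are properly infinite, and the inclusion is a homotopy equivalence.
It therefore induces equivalences on the outer terms of the fibre sequence, and so on $\GW$.
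\end{proof}

An \emph{isometry} $f\colon(\B^m,h)\to(\B^{m'},h')$ is a matrix with $f^*h'f=h$.
The target is the orthogonal sum of the image of $f$ and a finitely generated projective module
$f^\perp$ with a nondegenerate form.
We say that $f$ has \emph{positive complement} if the form on $f^\perp$ is positive, that is, if
$f^\perp$ is a Hilbert $\B$-module.
This amounts to $h'-h'fh^{-1}f^*h'\ge0$, so it is preserved by unital $*$-homomorphisms.

\begin{definition}
Let $\calC_q(\B)$ be the category whose objects are the forms isomorphic to $\B^{n,q}$ for some $n$,
and whose morphisms are the isometries with positive complement.
\end{definition}

This is a variant of Quillen's category $\langle S,X\rangle$ \cite{Gr}.
It is connected, since $\B^{0,q}$ maps to every object.
The next lemma shows that it measures the difference between definite and indefinite unitary groups.
For real orthogonal groups and $q=1$, that difference was studied by B\"okstedt, Brun and Dupont
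\cite{BBD} by another method.

\begin{lemma}\label{lem:ss}
For every field $\F$ there is a spectral sequence
\[
E^2_{p,j}=H_p(\calC_q(\B);\F)\otimes H_j(U_\infty(\B)^\delta;\F)
\Longrightarrow H_{p+j}(U_{\infty,q}(\B);\F).
\]
It is natural in $\B$ and compatible with the functors
$\B^{0,1}\oplus-\colon\calC_q(\B)\to\calC_{q+1}(\B)$.
\end{lemma}
\begin{proof}
Put $G=U_{\infty,q}(\B)$, and consider the contravariant functor
$T(E)=\varinjlim_n\Hom(E,\B^{n,q})$ from $\calC_q(\B)$ to nonempty $G$-sets.
It is a filtered colimit of representable functors, so its homotopy colimit is contractible.
Taking homotopy orbits gives
\[
BG\simeq\operatorname*{hocolim}_{E}\ EG\times_GT(E).
\]
Let $f,f'\colon E\to\B^{n,q}$ be morphisms.
The Hilbert modules $f^\perp$ and $f'^\perp$ are stably free and have the same class in $\K_0(\B)$.
After increasing $n$ they are isomorphic to the same free module, and by polar decomposition the
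isomorphisms can be taken unitary.
Hence $G$ acts transitively on $T(E)$, and the stabilizer $\bigcup_kU(f^\perp\oplus\B^k)$ of $f$ is
isomorphic to $U_\infty(\B)$.

For a finitely generated Hilbert module $P$, an isometric embedding $P\to\B^N$ gives a homomorphism
$U(P)\to U_\infty(\B)$ which is unique up to conjugation.
These homomorphisms identify the homology of each stabilizer with $H_*(U_\infty(\B)^\delta;\F)$,
compatibly with conjugations and with inclusions of stabilizers.
Thus $E\mapsto H_j(EG\times_GT(E);\F)$ is a constant functor, and the spectral sequence of the
homotopy colimit has the stated form.
All the constructions are natural in $\B$ and $q$.
\end{proof}

\subsection{Gram matrices and homotopy invariance}

Fix $q\ge1$.
Let $\sigma$ be a nonempty finite set, and let $\omega=(\omega_{xy})_{x,y\in\sigma}$ be a self-adjoint
matrix with entries in $M_q(\B)$.
We call $\omega$ \emph{admissible} if, for every $x\in\sigma$, the entry $\omega_{xx}$ is negative and
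invertible, and the Schur complement
\[
(\omega_{yz}-\omega_{yx}\omega_{xx}^{-1}\omega_{xz})_{y,z\ne x}
\]
is positive and invertible.
This is an open condition.
It is preserved by unital $*$-homomorphisms and by restriction to nonempty subsets of $\sigma$.
An admissible matrix defines an object $((\B^q)^\sigma,\omega)$ of $\calC_q(\B)$.
The inclusion of a nonempty subset of $\sigma$ defines a morphism, because its complement is contained
in the complement of a single summand.

\begin{lemma}\label{lem:gram}
Let $v_x\colon\B^{0,q}\to E=(\B^m,h)$, $x\in\sigma$, be morphisms in $\calC_q(\B)$, not necessarily
distinct, and put $\omega_{xy}=v_x^*hv_y$.
Then $\omega+\frac12$ is admissible, and
\[
f\colon((\B^q)^\sigma,\omega+\tfrac12)\longrightarrow E\oplus((\B^q)^\sigma,1),\qquad
f(\xi)=\Big(\sum_xv_x\xi_x,\ 2^{-1/2}\xi\Big)
\]
is a morphism.
\end{lemma}
\begin{proof}
The map $f$ is split injective and has Gram matrix $\omega+\frac12$, whose diagonal entries are $-\frac12$.
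Let $f_x$ be the restriction of $f$ to the $x$th summand.
Its image lies in $v_x(\B^q)\oplus\B^q\cong\B^{q,q}$, where it is given by the scalar vector
$(1,2^{-1/2})$.
Its complement in this submodule is given by $(2^{-1/2},1)$ and is positive.
The complement of the submodule itself is positive as well.
So $f_x^\perp$ is a Hilbert module.
The Schur complement at $x$ is the Gram matrix of a split injection of $(\B^q)^{\sigma\setminus\{x\}}$
into $f_x^\perp$, hence is positive and invertible.
Finally, $f^\perp\subset f_x^\perp$ is positive.
\end{proof}

\begin{proposition}\label{prop:homotopy}
Homotopic unital $*$-homomorphisms $\B\to\B'$ induce the same map
$H_*(\calC_q(\B);\F)\to H_*(\calC_q(\B');\F)$.
\end{proposition}
\begin{proof}
Every small category receives a weak equivalence from a poset \cite{dH}.
Hence a given homology class of $\calC_q(\B)$ is carried by a functor $F$ from the poset of simplices of
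a finite simplicial complex $X$ to $\calC_q(\B)$.
Let $\varphi_t$, $t\in[0,1]$, be a homotopy.
It suffices to show that $\varphi_0F$ and $\varphi_1F$ induce homotopic maps of nerves.

For each vertex $x$, choose a morphism $v_x\colon\B^{0,q}\to F(\{x\})$.
For a simplex $\sigma$, let $\omega^\sigma$ be the Gram matrix of the images in $F(\sigma)$ of the
$v_x$, $x\in\sigma$.
Morphisms are isometries, so $\omega^\sigma$ restricts to $\omega^{\sigma'}$ for $\sigma'\subset\sigma$.
Put $\omega_t^\sigma=\varphi_t(\omega^\sigma)$.
By Lemma \ref{lem:gram} we obtain functors
\[
F_t(\sigma)=((\B'^q)^\sigma,\omega_t^\sigma+\tfrac12)
\]
and natural transformations $F_t\to\varphi_tF\oplus W\leftarrow\varphi_tF$, where $W$ is the sum of one
copy of $\B'^{q,0}$ for each vertex of $X$.
So $F_t$ is homotopic to $\varphi_tF$.

Fix $t$, and consider the matrices
\[
\begin{bmatrix}\omega_t^\sigma+\frac12&\omega_t^\sigma\\ \omega_t^\sigma&\omega_s^\sigma+\frac12\end{bmatrix}
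\]
indexed by $\sigma\sqcup\sigma$.
For $s=t$ they are admissible, by Lemma \ref{lem:gram} with each $v_x$ listed twice.
Since $X$ is finite, they are admissible for all $s$ near $t$.
For such $s$ they define a functor which receives natural transformations from both $F_t$ and $F_s$.
The homotopy class of $F_t$ is therefore locally constant in $t$, hence constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unitary}]
(i) We use coefficients in a field $\F$.
Put $\B'=C(\Delta^m,\B)$, and pass to the colimit over $q$ in Lemma \ref{lem:ss}.
The inclusion $\B\to\B'$ has a left inverse, so the spectral sequence for $\B$ is a direct summand of
that for $\B'$.
Write $H_j(U_\infty(\B')^\delta)=H_j(U_\infty(\B)^\delta)\oplus V_j$.
By Proposition \ref{prop:homotopy}, the complementary spectral sequence has
\[
E^2_{p,j}=\varinjlim_qH_p(\calC_q(\B))\otimes V_j,
\]
and by Lemma \ref{lem:GW} it converges to zero.
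If $j$ were minimal with $V_j\ne0$, then $E^2_{0,j}=V_j$ would survive.
So all $V_j$ vanish.
As $m$ was arbitrary, \eqref{eq:BG} shows that $\eta_G$ is a homology equivalence for $G=U_\infty(\B)$.

It remains to pass to $G_0$.
The map $\eta_G$ lies over $B\pi$, where $\pi=G/G_0$, and it restricts to $\eta_{G_0}$ on the fibres.
The group $\pi$ acts trivially on the homology of both fibres, since conjugation by
$u\in U(M_n(\B))$ agrees on $U(M_n(\B))$ with conjugation by $u\oplus u^*\in G_0$.
Suppose that $\eta_{G_0}$ has a nonzero relative homology group, and let $V$ be the lowest one.
Let $I$ be the augmentation ideal of $\pi$.
Then $I^2V=0$, because $V$ is an extension of two trivial modules.
On the other hand, the Serre spectral sequence gives $V/IV=0$.
Hence $V=0$, a contradiction, and Lemma \ref{lem:MT} (i) applies.

(ii) The inclusion $U_0(\B)\to U_\infty(\B)_0$ is a weak homotopy equivalence \cite{Zh}.
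By Proposition \ref{prop:corner}, applied to $M_n(\B)$, it is also a homology equivalence of discrete
groups.
So (ii) follows from (i) and Lemma \ref{lem:MT} (i).
\end{proof}

\section{Homological stability for automorphism groups}\label{sec:stability}

In this section we prove the following theorem.

\begin{theorem}\label{thm:stability}
For a stable Kirchberg algebra $\A$, the homomorphism $\alpha\mapsto\alpha\otimes\id$ induces an
isomorphism $H_*(\Aut_0(\A)^\delta)\cong H_*(\Aut_0(\A\otimes\OI)^\delta)$.
\end{theorem}

The proof is an induction which passes from $\A$ to its iterated crossed products by free groups.
We first introduce a class of algebras closed under this operation.

\subsection{Marked algebras}

\begin{definition}
A \emph{marked algebra} is a separable $C^*$-algebra $\B$ together with a nondegenerate subalgebra
$\A$, which is a stable Kirchberg algebra, and a countable indexed family $(\B_\lambda)$ of closed
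$\A$-sub-bimodules with dense span, one of which is designated and equal to $\A$.
An \emph{isomorphism} of marked algebras with the same index set and designated index is a
$*$-isomorphism which maps each $\B_\lambda$ onto the corresponding bimodule.
\end{definition}

By nondegeneracy, $M(\A)\subset M(\B)$ and each $\B_\lambda$ is an $M(\A)$-bimodule.
The automorphisms of the marked algebra form a closed subgroup $\Aut_{\rm m}(\B)$ of the Polish group
$\Aut(\B)$.
We define abstract groups
\[
G(\B)=\{g\in\Aut_{\rm m}(\B)\mid\KK(g|_\A)=1\},\qquad U=U(M(\A)).
\]
Note that $\Ad(u)\in G(\B)$ for $u\in U$.
We mark $\B\otimes\OI$ by $\A\otimes\OI$ and the closed spans $\B_\lambda\otimes\OI$, and we write
$\iota(b)=b\otimes1$.

For $g=(g_1,\dots,g_p)\in G(\B)^p$, let $\B[g]$ be the full crossed product of $\B$ by the resulting
action of the free group $F_p$.
Denote its canonical unitaries by $t_w$, $w\in F_p$, and those of the generators by $t_1,\dots,t_p$.
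We mark $\B[g]$ by $\A$ and the bimodules $\B_\lambda t_w$.
Then $\B[g]\otimes\OI=(\B\otimes\OI)[g\otimes\id]$.

\begin{lemma}\label{lem:iso}
Isomorphisms $\psi\colon\B[g]\to\B[g']$ of marked algebras correspond bijectively to tuples
$(k;v_1,\dots,v_p)\in\Aut_{\rm m}(\B)\times U^p$ such that
\begin{equation}\label{eq:cocycle}
kg_i=\Ad(v_i)g_i'k\qquad(1\le i\le p).
\end{equation}
The correspondence is given by $\psi|_\B=k$ and $\psi(t_i)=v_it'_i$.
\end{lemma}
\begin{proof}
An isomorphism $\psi$ restricts to some $k\in\Aut_{\rm m}(\B)$.
It maps $\A t_i=t_i\A$ onto $\A t'_i$, so the unitary $v_i=\psi(t_i)t_i'^*$ multiplies $\A$ into itself
on both sides.
Thus $v_i\in U$, and \eqref{eq:cocycle} is the covariance relation.
The converse follows from the universal property of the crossed product.
\end{proof}

We call a marked algebra $\B$ \emph{absorbing} if it is isomorphic to $\B\otimes\OI$.
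The next lemma is the usual McDuff type criterion (cf.\ \cite[Proposition 2.3.5]{Ro}, \cite{Sz}), with
attention paid to the marking.

\begin{lemma}\label{lem:mcduff}
A marked algebra $\B$ is absorbing if and only if there are unital $*$-homomorphisms
$\pi_n\colon\OI\to M(\A)$ such that
\begin{equation}\label{eq:central}
\|[\pi_n(d),b]\|\to0\qquad(d\in\OI,\ b\in\B).
\end{equation}
In this case there is a point-norm continuous family of isomorphisms
$\theta_t\colon\B\to\B\otimes\OI$, $0\le t<1$, which converges to $\iota$ as $t\to1$.
In particular $\KK(\theta_t|_\A)=\KK(\iota|_\A)$.
\end{lemma}
\begin{proof}
Since $\OI\cong\OI^{\otimes\infty}$, there is an asymptotically central sequence of unital
endomorphisms $\epsilon_n$ of $\OI$.
If $\psi\colon\B\to\B\otimes\OI$ is an isomorphism, then $\pi_n(d)=\psi^{-1}(1\otimes\epsilon_n(d))$
satisfies \eqref{eq:central}.
By \cite{Ph} there is a path of isomorphisms $\kappa_t\colon\OI\to\OI\otimes\OI$ converging to
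$d\mapsto d\otimes1$.
We may take $\theta_t=(\psi^{-1}\otimes\id)(\id\otimes\kappa_t)\psi$.

Conversely, assume \eqref{eq:central}.
The flip of $\OI\otimes\OI$ is approximately inner, so there is a unitary $v$ with
$v^*(1\otimes d)v$ close to $d\otimes1$ for $d$ in a given finite set.
For large $n$, the unitary $w=(\pi_n\otimes\id)(v)\in M(\A\otimes\OI)$ almost commutes with a given
finite subset of $\iota(\B)$, and $w^*(b\otimes d)w$ is close to $\iota(b\pi_n(d))$.
The latter element belongs to $\iota(\B_\lambda)$ if $b\in\B_\lambda$.

Let $(b_i)$ be a dense sequence in $\B$, and let $x_i\in\B_{\lambda_i}\otimes\OI$ be a sequence which
contains a dense subset of every $\B_\lambda\otimes\OI$.
By the previous paragraph we can choose inductively unitaries $w_n\in M(\A\otimes\OI)$ and elements
$b_{i,n}\in\B_{\lambda_i}$, $i\le n$, with the following properties.
The product $W_n=w_1\cdots w_n$ satisfies $\|W_n^*x_iW_n-\iota(b_{i,n})\|<2^{-n}$, and $w_n$ commutes up
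to $2^{-n}$ with $\iota(b_i)$ and $\iota(b_{i,m})$ for $i\le m<n$.
Then $\psi=\lim_n\Ad(W_n)\iota$ exists, is isometric, and maps $\B_\lambda$ into $\B_\lambda\otimes\OI$.
Since $\|\psi(b_{i,n})-x_i\|<2^{1-n}$, it maps $\B_\lambda$ onto $\B_\lambda\otimes\OI$.
\end{proof}

\subsection{The complex of absorbing tuples}

Let $\B$ be an absorbing marked algebra and put $G=G(\B)$.
Let $Z_p(\B)$ be the set of $(g_0,\dots,g_p)\in G^{p+1}$ for which there is a sequence $\pi_n$ satisfying
\eqref{eq:central} and
\begin{equation}\label{eq:agree}
\|(g_i(\pi_n(d))-g_j(\pi_n(d)))a\|\to0\qquad(d\in\OI,\ a\in\A,\ 0\le i,j\le p).
\end{equation}
This defines a simplicial subset $Z(\B)\subset EG$ with $Z_0(\B)=G$.
The algebra $\B[g]$ is generated by $\B$ and the $\A t_i$, and
$[\pi_n(d),at_i]=(\pi_n(d)a-ag_i(\pi_n(d)))t_i$.
Hence Lemma \ref{lem:mcduff} gives
\begin{equation}\label{eq:Z}
(1,g_1,\dots,g_p)\in Z_p(\B)\quad\Longleftrightarrow\quad\B[g_1,\dots,g_p]\text{ is absorbing}.
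\end{equation}

The simplicial group $\Sigma_p=(U^{p+1}\rtimes G)\times G$ acts on $EG$ by
\[
(u_0,\dots,u_p;h,k)\cdot(g_i)_i=(\Ad(u_i)hg_ik^{-1})_i .
\]
This action preserves $Z(\B)$.
To see this, replace $\pi_n$ by $k\pi_n$, and note that $(ux_nu^*-x_n)a\to0$ for $u\in U$ and $a\in\A$
whenever a bounded sequence $x_n\in M(\A)$ asymptotically commutes with $\A$.

The next lemma rests on the fact that absorbing tuples are generic.
Its use here was suggested by the notion of ample generics \cite{KR}.

\begin{lemma}\label{lem:contractible}
The simplicial set $Z(\B)$ is contractible.
\end{lemma}
\begin{proof}
Let $\calP$ be the Polish space of continuous paths $c\colon[0,1]\to\Aut_{\rm m}(\B)$ with $c(0)=\id$.
For $c\in\calP$ we have $c(1)\in G$.
For a simplex $z=(g_0,\dots,g_p)$ of $Z(\B)$, put
\[
\calP_z=\{c\in\calP\mid(z,c(1))\in Z_{p+1}(\B)\}.
\]
By Baire's theorem and the cone criterion, it suffices to show that $\calP_z$ is a dense $G_\delta$.

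Fix finitely many elements $d,b,a$ and $\varepsilon>0$.
The existence of a unital $*$-homomorphism $\pi\colon\OI\to M(\A)$ which makes the corresponding norms in
\eqref{eq:central} and \eqref{eq:agree} smaller than $\varepsilon$ is an open condition on $c(1)$, since
$g\mapsto g(\pi(d))a=g(\pi(d)g^{-1}(a))$ is continuous.
By separability, $\calP_z$ is a countable intersection of such open sets.

To prove density, note that $\B[g_0^{-1}g_1,\dots,g_0^{-1}g_p]$ is absorbing by \eqref{eq:Z}.
Let $\theta_t$ be the isomorphisms which Lemma \ref{lem:mcduff} provides for this algebra.
They restrict to isomorphisms $\B\to\B\otimes\OI$.
For $g\in\Aut_{\rm m}(\B)$, define elements of $\Aut_{\rm m}(\B)$ by
\[
\Theta_t(g)=\theta_t^{-1}(g\otimes\id)\theta_t\quad(t<1),\qquad\Theta_1(g)=g.
\]
The map $(t,g)\mapsto\Theta_t(g)$ is continuous.
At $t=1$ this follows from
\[
\|\Theta_t(g)(b)-g'(b)\|\le\|\theta_t(b)-\iota(b)\|+\|g(b)-g'(b)\|+\|\iota(g'(b))-\theta_t(g'(b))\|.
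\]
Given $c\in\calP$, the paths
\[
c_t(s)=g_0\,\Theta_{1-s(1-t)}(g_0^{-1}c(s))
\]
therefore belong to $\calP$ and converge to $c$ as $t\to1$.
Fix $t<1$, and put $\pi_n(d)=\theta_t^{-1}(1\otimes\epsilon_n(d))$ with $\epsilon_n$ as in the proof of
Lemma \ref{lem:mcduff}.
This sequence is asymptotically central in the crossed product, so it satisfies \eqref{eq:central} and
\eqref{eq:agree} for $z$.
It is fixed by every $\Theta_t(g)$, so that $c_t(1)\pi_n=g_0\pi_n$.
Hence $c_t\in\calP_z$.
\end{proof}

Let $\sigma$ denote the maps $g\mapsto g\otimes\id$ and $u\mapsto u\otimes1$.
They map $Z(\B)$ equivariantly to $Z(\B\otimes\OI)$.

\begin{lemma}\label{lem:orbits}
\begin{enumerate}
\item Every orbit in $Z_p(\B)$ contains a point $(1,g)$ with $g\in G^p$.
There is a surjective homomorphism from the stabilizer of $(1,g)$ onto $G(\B[g])$ which is compatible
with $\sigma$ and induces an isomorphism in homology.
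\item The map $\sigma$ induces a bijection between the orbits in $Z_p(\B)$ and those in
$Z_p(\B\otimes\OI)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The first assertion is clear.
An element $(u_0,\dots,u_p;h,k)$ sends $(1,g)$ to $(1,g')$ if and only if $k=\Ad(u_0)h$ and
\eqref{eq:cocycle} holds with $v_i=u_0u_i^*$.
By Lemma \ref{lem:iso} it then determines an isomorphism $\B[g]\to\B[g']$ which is $\KK$-trivial on $\A$,
and every such isomorphism arises in this way.
This assignment respects composition, because
\[
u_0h(u_0')\,(u_ih(u_i'))^*=k(u_0'u_i'^*)\,u_0u_i^*.
\]
For $g'=g$ we obtain the required surjection.
Its kernel consists of the elements $(u,\dots,u;\Ad(u^*),1)$ and is isomorphic to $U$, which is acyclic
by Corollary \ref{cor:multiplier}.

(ii) Fix an isomorphism $\theta\colon\B\to\B\otimes\OI$ with $\KK(\theta|_\A)=\KK(\iota|_\A)$.
Conjugation by $\theta$ induces a bijection between the two sets of orbits.
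Let $(1,g)\in Z_p(\B)$.
By \eqref{eq:Z} and Lemma \ref{lem:mcduff} there are isomorphisms
\[
(\B\otimes\OI)[\theta g\theta^{-1}]\longleftarrow\B[g]\longrightarrow
\B[g]\otimes\OI=(\B\otimes\OI)[\sigma(g)],
\]
both of which restrict to the class $\KK(\iota|_\A)$ on $\A$.
By the proof of (i), the points $(1,\theta g\theta^{-1})$ and $(1,\sigma(g))$ lie in the same orbit.
So $\sigma$ induces the same map on orbits as conjugation by $\theta$.
\end{proof}

\subsection{The diagonal argument}

\begin{proof}[Proof of Theorem \ref{thm:stability}]
For an absorbing marked algebra $\B$, regard $G=G(\B)$ as a subgroup of $G'=G(\B\otimes\OI)$ through
$\sigma$, and put $R_n(\B)=H_n(BG',BG)$.
We prove by induction on $n$ that $R_n(\B)=0$ for all absorbing $\B$.
The theorem is the case $\B=\A$, marked by $\A$ alone.

The case $n=0$ is trivial.
Let $n\ge1$, and assume the assertion in degrees less than $n$.
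Let $Y_p=E\Sigma_p\times_{\Sigma_p}Z_p(\B)$, and define $Y'_p$ in the same way for $\B\otimes\OI$.
The projections $\Sigma_p\to G\times G$ give a map
\[
|Y|\longrightarrow B(G\times G).
\]
On $m$-simplices in the group direction, it is the map
$\Sigma_\bullet^m\times Z_\bullet(\B)\to(G\times G)^m$.
This is a weak equivalence by Lemma \ref{lem:contractible}, since $\Sigma_\bullet=EU\times G\times G$ as a
simplicial set.
Hence $|Y|\simeq B(G\times G)$, and likewise $|Y'|\simeq B(G'\times G')$.
We obtain a spectral sequence
\[
E^1_{p,j}=H_j(Y'_p,Y_p)\Longrightarrow H_{p+j}(B(G'\times G'),B(G\times G)).
\]
By Lemma \ref{lem:orbits},
\[
E^1_{p,j}\cong\bigoplus R_j(\B[g]),
\]
where $(1,g)$ runs over representatives of the orbits in $Z_p(\B)$.
Each $\B[g]$ is absorbing, so $E^1_{p,j}=0$ for $j<n$.
Therefore the edge homomorphism
\[
R_n(\B)\cong E^1_{0,n}\longrightarrow H_n(B(G'\times G'),B(G\times G))
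\]
is surjective.
For $p=0$, the homomorphism of Lemma \ref{lem:orbits} (i) has the section $k\mapsto(1;k,k)$.
So the edge homomorphism is the map $\Delta_*$ induced by the diagonal.

Now let $x\in R_n(\B)$, and let $i(k)=(k,1)$ be the inclusion of the first factor.
Then $i_*x=\Delta_*y$ for some $y\in R_n(\B)$.
Projecting to the second factor gives $0=y$, and projecting to the first gives $x=y$.
Thus $R_n(\B)=0$.
\end{proof}

\section{The Mather--Thurston theorem for $\Aut(\A)$}\label{sec:main}

In this section we prove the main theorem, first for stable and then for unital algebras.

\begin{theorem}\label{thm:main}
For every Kirchberg algebra $\A$, the group $\Aut(\A)$ has \textup{(MT)}.
\end{theorem}

\subsection{Actions of cubical groups}

In this subsection $\A$ is a stable Kirchberg algebra.
Let $X$ be a finite connected locally CAT(0) cube complex with a base point, and put $\Gamma=\pi_1(X)$.
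Then $X$ is a model for $B\Gamma$.
The group $\Gamma$ is torsion-free, has the Haagerup property \cite{NR}, and is exact \cite{CN}.
For an action $\alpha$ of $\Gamma$ on a $C^*$-algebra, let $\E_\alpha$ be the $C(X)$-algebra of sections
of the associated flat bundle.
For an action on $\A$, this bundle is classified by $\eta\circ B\alpha\colon X\to B\Aut(\A)$.

The next lemma is Meyer's argument in \cite[Section 3]{Me}.
It is stated there for amenable groups, but uses amenability only through the theorem of Higson and
Kasparov \cite{HK}.

\begin{lemma}\label{lem:meyer}
\begin{enumerate}
\item Every pointed map $f\colon X\to B\Aut_0(\A)$ is pointed homotopic to $\eta\circ B\beta$ for some
homomorphism $\beta\colon\Gamma\to\Aut_0(\A)$.
\item Let $\alpha,\beta\colon\Gamma\to\Aut_0(\A)$ be homomorphisms such that $\eta\circ B\alpha$ and
$\eta\circ B\beta$ are pointed homotopic.
Then there is an invertible $x\in\KK^\Gamma(\alpha,\beta)$ whose image in $\KK(\A,\A)$ is $1$.
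\end{enumerate}
\end{lemma}
\begin{proof}
The universal cover $\widetilde X$ is a universal proper $\Gamma$-space.
By \cite{HK} there is a nuclear proper $\Gamma$-algebra which is $\KK^\Gamma$-equivalent to $\mathbb C$.
Under this hypothesis, \cite[Proposition 3.4]{Me} says that the functor
\[
C_0(\widetilde X)\otimes-\colon\KK^\Gamma\longrightarrow\KK^{\Gamma\ltimes\widetilde X}
\]
is fully faithful.
It also says that a nuclear object is equivalent to the image of a nuclear $\Gamma$-algebra whenever its
two pullbacks to $\widetilde X\times\widetilde X$ are equivalent.
Since $\Gamma$ acts freely and properly, $\KK^{\Gamma\ltimes\widetilde X}$ is equivalent to the
$C(X)$-linear Kasparov category $\KK^X$, and the functor becomes $\alpha\mapsto\E_\alpha$.

(i) The map $f$ classifies a locally trivial bundle over $X$ whose fibre at the base point is identified
with $\A$.
Let $\E$ be its algebra of sections.
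The two pullbacks of $\E$ to $\widetilde X\times\widetilde X$ are equivariantly isomorphic, because the
two projections are equivariantly homotopic.
Hence $\E$ is $\KK^X$-equivalent to $\E_\beta$ for an action $\beta$ on a separable nuclear algebra $\A'$.
By \cite[Theorem 2.1]{Me} we may assume that $\A'$ is a stable Kirchberg algebra.
By Kirchberg's classification theorem (see \cite{Da09}, \cite{Ga}), locally trivial bundles of stable
Kirchberg algebras over a finite complex are isomorphic if they are $\KK^X$-equivalent.
So $\E_\beta\cong\E$.

We identify $\A'$ with $\A$ through this isomorphism at the base point.
Then $\eta\circ B\beta$ and $f$ are pointed homotopic as maps to $B\Aut(\A)$.
Looking at $\pi_1$, we see that $\beta$ takes values in $\Aut_0(\A)$.
The homotopy lifts to the universal cover $B\Aut_0(\A)$.

(ii) There is an isomorphism $\E_\alpha\cong\E_\beta$ which is the identity on the fibre at the base
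point.
Its class comes from an invertible $x\in\KK^\Gamma(\alpha,\beta)$, and restriction to that fibre recovers
the image of $x$ in $\KK(\A,\A)$.
\end{proof}

We need two results of Gabe and Szab\'o \cite[Section 6]{GS} for countable groups $\Gamma$.
\begin{itemize}
\item[(GS1)] If $\Gamma$ is exact and has the Haagerup property, then it has an amenable action on $\OI$.
\item[(GS2)] If $\alpha,\beta$ are amenable pointwise outer actions of $\Gamma$ on stable Kirchberg
algebras, then every invertible element of $\KK^\Gamma(\alpha,\beta)$ is induced by a cocycle conjugacy.
\end{itemize}

\begin{lemma}\label{lem:model}
There is an action $\gamma$ of $\Gamma$ on $\OI$ with the following properties.
For every homomorphism $\alpha\colon\Gamma\to\Aut_0(\A)$, the action $\alpha\otimes\gamma$ is amenable and
pointwise outer, and for every field $\F$,
\[
(\alpha\otimes\gamma)_*=(\alpha\otimes\id)_*\colon
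H_*(\Gamma;\F)\longrightarrow H_*(\Aut_0(\A\otimes\OI)^\delta;\F).
\]
\end{lemma}
\begin{proof}
Let $\gamma_0$ be the tensor product of the action in (GS1) with the Bernoulli shift on
$\OI^{\otimes\Gamma}$.
Put $\gamma=\gamma_0^{\otimes\infty}\otimes\id_{\OI}$, regarded as an action on $\OI$.
The action $\alpha\otimes\gamma$ has an amenable tensor factor, so it is amenable.
For $g\ne1$, choose $y$ with $\gamma_{0,g}(y)\ne y$, and let $y_n$ be the copy of $y$ in the $n$th
tensor factor.
The sequence $1\otimes y_n$ asymptotically commutes with $\A\otimes\OI$.
An inner automorphism would therefore change it by a sequence which tends strictly to zero.
The automorphism $\alpha_g\otimes\gamma_g$ does not, so it is outer.

Let $\mu\colon\Aut(\OI)^2\to\Aut(\OI)$ be the tensor product, transported by an isomorphism
$\OI\otimes\OI\cong\OI$.
By construction, each of the actions $\mu(\gamma,\gamma)$, $\mu(\gamma,\id)$ and $\mu(\id,\gamma)$ is
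conjugate to $\gamma$.
We claim that $\gamma_*\colon H_n(\Gamma;\F)\to H_n(\Aut(\OI)^\delta;\F)$ is zero for $n\ge1$.
If this holds in the positive degrees below $n$, the K\"unneth formula gives
\[
\gamma_*z=\mu(\gamma,\gamma)_*z=\mu(\gamma,\id)_*z+\mu(\id,\gamma)_*z=2\gamma_*z
\]
for $z\in H_n(\Gamma;\F)$, which proves the claim.

Every automorphism of $\OI$ is $\KK$-trivial, so $\alpha\otimes\gamma$ is the composite
\[
\Gamma\xrightarrow{\ \Delta\ }\Gamma\times\Gamma\xrightarrow{\ \alpha\times\gamma\ }
\Aut_0(\A)\times\Aut(\OI)\xrightarrow{\ \otimes\ }\Aut_0(\A\otimes\OI).
\]
By the K\"unneth formula and the claim, the induced map does not change when $\gamma$ is replaced by the
trivial action.
\end{proof}

\begin{proposition}\label{prop:uniqueness}
Let $\alpha,\beta\colon\Gamma\to\Aut_0(\A)$ be homomorphisms such that $\eta\circ B\alpha$ and
$\eta\circ B\beta$ are pointed homotopic.
Then $\alpha_*=\beta_*$ as maps $H_*(\Gamma;\F)\to H_*(\Aut_0(\A)^\delta;\F)$.
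\end{proposition}
\begin{proof}
Put $G=\Aut_0(\A\otimes\OI)^\delta$ and $U=U(M(\A\otimes\OI))^\delta$.
Take $x$ from Lemma \ref{lem:meyer} (ii) and $\gamma$ from Lemma \ref{lem:model}.
Applying (GS2) to $x\otimes1_\gamma$, we find an automorphism $\varphi$ and a
$(\beta\otimes\gamma)$-cocycle $u\colon\Gamma\to U$ such that
\[
\varphi(\alpha\otimes\gamma)_g\varphi^{-1}=\Ad(u_g)(\beta\otimes\gamma)_g\qquad(g\in\Gamma).
\]
Moreover $\KK(\varphi)=1$.
So $\varphi\in G$, and conjugation by $\varphi$ is trivial on $H_*(G;\F)$.

By Corollary \ref{cor:multiplier}, the inclusion $G\to U\rtimes G$ is a homology equivalence.
Its two left inverses $(v,h)\mapsto h$ and $(v,h)\mapsto\Ad(v)h$ therefore induce the same map in
homology.
Composing them with the homomorphism $g\mapsto(u_g,(\beta\otimes\gamma)_g)$, we obtain
$(\beta\otimes\gamma)_*=(\alpha\otimes\gamma)_*$.
By Lemma \ref{lem:model}, $(\alpha\otimes\id)_*=(\beta\otimes\id)_*$.
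Theorem \ref{thm:stability} now gives $\alpha_*=\beta_*$.
\end{proof}

\subsection{Stable Kirchberg algebras}

Leary \cite[Theorem A]{Le} assigns to each finite simplicial complex $P$ a finite locally CAT(0) cube
complex $T_P$ and a homology equivalence $t_P\colon T_P\to P$.
The construction is natural for inclusions of subcomplexes.

\begin{proof}[Proof of Theorem \ref{thm:main} for stable $\A$]
Put $G=\Aut_0(\A)$, and use coefficients in a field $\F$.
By Lemma \ref{lem:MT} (i), we must show that $\eta_*\colon H_n(BG^\delta)\to H_n(BG)$ is bijective.

A class in $H_n(BG)$ lies in the image of $f_*$ for a pointed map $f\colon P\to BG$ from a finite
connected simplicial complex.
By Lemma \ref{lem:meyer} (i), the map $f\circ t_P$ factors through $\eta$ up to homotopy.
Hence $\eta_*$ is surjective.

Suppose that $\eta_*z=0$.
Then there are finite connected simplicial complexes $Q\subset P$, pointed maps
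$a\colon Q\to BG^\delta$ and $f\colon P\to BG$ with $f|_Q=\eta\circ a$, and a class $y\in H_n(Q)$ such that
$a_*y=z$ and $y$ maps to zero in $H_n(P)$.
We regard $y$ as a class in $H_n(T_Q)$.
Let $j\colon\pi_1(T_Q)\to\pi_1(T_P)$ be the homomorphism induced by the inclusion, so that $j_*y=0$.
The map $a\circ t_Q$ is given by a homomorphism $\alpha\colon\pi_1(T_Q)\to G$.
Lemma \ref{lem:meyer} (i) provides $\beta\colon\pi_1(T_P)\to G$ with $\eta\circ B\beta$ pointed homotopic
to $f\circ t_P$.
Then $\eta\circ B\alpha$ and $\eta\circ B(\beta j)$ are pointed homotopic, and
Proposition \ref{prop:uniqueness} gives
\[
z=\alpha_*y=\beta_*j_*y=0.\qedhere
\]
\end{proof}

\subsection{Unital Kirchberg algebras}

\begin{proof}[Proof of Theorem \ref{thm:main} for unital $\A$]
Put $\A_s=\A\otimes\calK$.
Let $e_{ij}\in1\otimes\calK$ be matrix units, put $p=e_{11}$, and identify $\A$ with $p\A_sp$.
Consider the topological group
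\[
G=\{(\alpha,v)\in\Aut(\A_s)\times\A_s\mid v^*v=\alpha(p),\ vv^*=p\}
\]
with product $(\alpha,v)(\beta,w)=(\alpha\beta,v\alpha(w))$.

The homomorphism $(\alpha,v)\mapsto\alpha$ has kernel $U(\A)$.
Its image is the group $Q$ of automorphisms which fix $[p]\in\K_0(\A_s)$.
When $\|\alpha(p)-p\|<1$, the polar part of $p\alpha(p)$ gives a continuous local section.
The group $Q$ contains $\Aut_0(\A_s)$, so it has (MT) by the stable case.
The kernel has (MT) by Theorem \ref{thm:unitary} (ii).
Hence $G$ has (MT) by Lemma \ref{lem:MT} (ii).

There is also a homomorphism
\[
G\longrightarrow\Aut(\A),\qquad(\alpha,v)\longmapsto\Ad(v)\circ\alpha|_\A,
\]
with the continuous section $\beta\mapsto(\beta\otimes\id,p)$.
The map $u\mapsto(\Ad(u),pu^*)$ is an isomorphism of topological groups from $U(M(\A_s))$, with the
strict topology, onto its kernel.
The inverse is
\[
(\alpha,v)\longmapsto\sum_i\alpha(e_{i1})v^*e_{1i}.
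\]
By Corollary \ref{cor:multiplier} and Lemma \ref{lem:MT} (ii), the group $\Aut(\A)$ has (MT).
\end{proof}

An acyclic map induces isomorphisms in all generalized homology theories.
For oriented bordism this reads as follows.

\begin{corollary}
Let $\A$ be a Kirchberg algebra.
Every locally trivial bundle with fibre $\A$ over a closed oriented manifold is cobordant to a flat
bundle, which is unique up to flat cobordism.
\end{corollary}

\section{Reciprocality and gauge actions in group homology}\label{sec:reciprocal}

By Theorem \ref{thm:main}, the abstract group $\Aut_0(\A)$ is perfect.
It therefore has a universal central extension $\widetilde{\Aut}_0(\A)$.

\begin{corollary}\label{cor:low}
For every Kirchberg algebra $\A$ there are natural isomorphisms
\[
H_2(\Aut_0(\A)^\delta)\cong\pi_1(\Aut(\A)),\qquad
H_3(\widetilde{\Aut}_0(\A))\cong\pi_2(\Aut(\A)).
\]
\end{corollary}
\begin{proof}
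For a perfect group $G$ with universal central extension $\widetilde G$, one has
$\pi_2(BG^+)=H_2(G)$ and $\pi_3(BG^+)=H_3(\widetilde G)$ \cite[Section IV.1]{We}.
For $G=\Aut_0(\A)^\delta$, the space $BG^+$ is $B\Aut_0(\A)$.
\end{proof}

\begin{theorem}\label{thm:reciprocal}
Let $\A,\B$ be unital UCT Kirchberg algebras with finitely generated $\K$-groups.
\begin{enumerate}
\item $H_n(\Aut(\A)^\delta)\cong H_n(\Aut(\widehat{\A})^\delta)$ for all $n$.
\item $\B$ is isomorphic to $\A$ or to $\widehat{\A}$ if and only if
\[
H_2(\Aut_0(\A)^\delta)\cong H_2(\Aut_0(\B)^\delta),\qquad
H_3(\widetilde{\Aut}_0(\A))\cong H_3(\widetilde{\Aut}_0(\B)).
\]
\end{enumerate}
\end{theorem}
\begin{proof}
We use the two main results of \cite{So24}.
The first says that $\pi_i(\Aut(\A))\cong\pi_i(\Aut(\B))$ for $i=1,2$ if and only if $\B$ is isomorphic to
$\A$ or to $\widehat{\A}$.
With Corollary \ref{cor:low}, this gives (ii).

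The second says that Spanier--Whitehead duality for bundles gives a bijection
$[X,B\Aut(\A)]\cong[X,B\Aut(\widehat{\A})]$, natural in the finite CW complex $X$.
For any space $Y$, the group $H_n(Y)$ is the colimit of the groups $H_n(X)$ over the category of pairs
$(X,\xi)$ with $X$ finite and $\xi\in[X,Y]$.
Indeed, every element of the colimit is represented on a single $X$ by taking disjoint unions, every class
of $Y$ comes from a finite complex, and a class which vanishes in $Y$ vanishes in a larger finite complex
over $Y$.
Hence $H_n(B\Aut(\A))\cong H_n(B\Aut(\widehat{\A}))$, and (i) follows from Theorem \ref{thm:main}.
\end{proof}

Through Corollary \ref{cor:low}, a circle action on $\A$ defines an element of the Schur multiplier
$H_2(\Aut_0(\A)^\delta)$.
The results of \cite{MS24} and \cite[Theorem 7.1]{MS25} recalled in the introduction then take the
following form.

\begin{corollary}
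A simple Cuntz--Krieger algebra $\calO_A$ is determined, among such algebras, by the two groups
$H_2(\Aut_0(\calO_A)^\delta)$ and $H_3(\widetilde{\Aut}_0(\calO_A))$.
There is an isomorphism between the Schur multipliers of $\Aut_0(\calO_A)$ and
$\Aut_0(\widehat{\calO}_A)$ which matches the classes of the gauge actions.
\end{corollary}

\section{Examples}\label{sec:examples}

\noindent
{\bf 1.} $\Aut(\calO_2)^\delta$ and $\Aut(\OI)^\delta$ are acyclic.

The automorphism group of a strongly self-absorbing $C^*$-algebra is contractible \cite{DP16}.
By Theorem \ref{thm:main}, the automorphism group of every strongly self-absorbing Kirchberg algebra is
therefore acyclic as an abstract group.

\medskip

\noindent
{\bf 2.} For $2\le n<\infty$, the group $\Aut(\calO_n)$ is perfect, and its Schur multiplier is
$\Z/(n-1)\Z$, generated by the gauge action.

By \cite{Da07}, the group $\Aut(\calO_n)$ is path connected and has fundamental group $\Z/(n-1)\Z$.
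So Corollary \ref{cor:low} gives the Schur multiplier.
Let $S_1,\dots,S_n$ be the canonical generators of $\calO_n$.
The continuous map $\alpha\mapsto\sum_i\alpha(S_i)S_i^*$ sends the gauge action to the loop of scalars in
$U(\calO_n)$.
This loop represents $[1]\in\K_0(\calO_n)$, which has order $n-1$.
Hence the gauge action is a generator.
Since $\widehat{\calO}_n=M_{n-1}(\OI)$ \cite{MS25}, the abstract groups $\Aut(\calO_n)$ and
$\Aut(M_{n-1}(\OI))$ have the same homology in all degrees.

\medskip

\noindent
{\bf 3.} $(B\Aut(\OI\otimes\calK)^\delta)^+\simeq BGL_1(KU)$.

Dadarlat and Pennig \cite{DP15} identified $B\Aut(\OI\otimes\calK)$ with the space $BGL_1(KU)$ which
classifies the twists of complex $\K$-theory.
By Theorem \ref{thm:main}, this space is the plus construction of a discrete automorphism group.
In particular $H^*(\Aut_0(\OI\otimes\calK)^\delta;\mathbb Q)$ is an exterior algebra with one generator in
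each of the degrees $3,5,7,\dots$.

The corresponding statement for the ordinary twists is false.
The unitary group of $\ell^2$ is acyclic \cite{HM}, so it is the universal central extension of
$\Aut(\calK)$.
Hence $H_2(\Aut(\calK)^\delta)\cong\bbT$, whereas $B\Aut(\calK)=K(\Z,3)$ has trivial second homology.

\medskip

\noindent
{\bf 4.} $(B\Out(\calO_2)^\delta)^+\simeq K(\bbT^\delta,3)$.

Let $Y$ be the classifying space of the crossed module $U(\calO_2)^\delta\to\Aut(\calO_2)^\delta$, which
has kernel $\bbT^\delta$ and cokernel $\Out(\calO_2)^\delta$.
There are fibre sequences
\[
BU(\calO_2)^\delta\to B\Aut(\calO_2)^\delta\to Y,\qquad
Y\to B\Out(\calO_2)^\delta\to K(\bbT^\delta,3),
\]
where the last map is the universal lifting obstruction.
The group $U(\calO_2)$ is weakly contractible \cite{Zh}, so $U(\calO_2)^\delta$ is acyclic by
Theorem \ref{thm:unitary}.
By {\bf 1} and the first sequence, $Y$ is acyclic.
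The last map is therefore acyclic.
Thus $\Out(\calO_2)$ has trivial homology in degrees $1$ and $2$, and the lifting obstruction gives an
isomorphism $H_3(\Out(\calO_2)^\delta)\cong\bbT$.

\begin{thebibliography}{99}

\bibitem{Bl} B. Blackadar, \emph{K-theory for operator algebras}, 2nd ed., Cambridge Univ. Press, 1998.

\bibitem{BBD} M. B\"okstedt, M. Brun and J. Dupont, \emph{Homology of $O(n)$ and $O^1(1,n)$ made
discrete: an application of edgewise subdivision}, J. Pure Appl. Algebra {\bf 123} (1998), 131--152.

\bibitem{CN} S. Campbell and G. A. Niblo, \emph{Hilbert space compression and exactness of discrete
groups}, J. Funct. Anal. {\bf 222} (2005), 292--305.

\bibitem{CP} G. Corti\~nas and N. C. Phillips, \emph{Algebraic K-theory and properly infinite
$C^*$-algebras}, arXiv:1402.3197.

\bibitem{Cu} J. Cuntz, \emph{K-theory for certain $C^*$-algebras}, Ann. of Math. {\bf 113} (1981),
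181--197.

\bibitem{Da07} M. Dadarlat, \emph{The homotopy groups of the automorphism group of Kirchberg algebras},
J. Noncommut. Geom. {\bf 1} (2007), 113--139.

\bibitem{Da09} M. Dadarlat, \emph{Fiberwise KK-equivalence of continuous fields of $C^*$-algebras},
J. K-Theory {\bf 3} (2009), 205--219.

\bibitem{DP15} M. Dadarlat and U. Pennig, \emph{Unit spectra of K-theory from strongly self-absorbing
$C^*$-algebras}, Algebr. Geom. Topol. {\bf 15} (2015), 137--168.

\bibitem{DP16} M. Dadarlat and U. Pennig, \emph{A Dixmier--Douady theory for strongly self-absorbing
$C^*$-algebras}, J. Reine Angew. Math. {\bf 718} (2016), 153--181.

\bibitem{Ga} J. Gabe, \emph{Classification of $\OI$-stable $C^*$-algebras}, Mem. Amer. Math. Soc.
{\bf 293} (2024).

\bibitem{GS} J. Gabe and G. Szab\'o, \emph{The dynamical Kirchberg--Phillips theorem}, Acta Math.
{\bf 232} (2024), 1--77.

\bibitem{Gr} D. Grayson, \emph{Higher algebraic K-theory II (after Daniel Quillen)}, Lecture Notes in
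Math. {\bf 551}, Springer, 1976, 217--240.

\bibitem{HM} P. de la Harpe and D. McDuff, \emph{Acyclic groups of automorphisms}, Comment. Math. Helv.
{\bf 58} (1983), 48--71.

\bibitem{HK} N. Higson and G. Kasparov, \emph{E-theory and KK-theory for groups which act properly and
isometrically on Hilbert space}, Invent. Math. {\bf 144} (2001), 23--74.

\bibitem{dH} M. L. del Hoyo, \emph{On the subdivision of small categories}, Topology Appl. {\bf 155}
(2008), 1189--1200.

\bibitem{Iz} M. Izumi, \emph{Group actions on operator algebras}, Proc. International Congress of
Mathematicians (Hyderabad, 2010), Vol. III, 1528--1548.

\bibitem{IM} M. Izumi and H. Matui, \emph{Poly-$\Z$ group actions on Kirchberg algebras II}, Invent.
Math. {\bf 224} (2021), 699--766.

\bibitem{Kam} H. Kamikawa, \emph{The homotopy groups of the equivariant automorphism group of Kirchberg
algebras with compact group actions and equivariant Dadarlat--Pennig theory}, arXiv:2606.09212.

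\bibitem{KT} D. M. Kan and W. P. Thurston, \emph{Every connected space has the homology of a
$K(\pi,1)$}, Topology {\bf 15} (1976), 253--258.

\bibitem{KW} M. Karoubi and M. Wodzicki, \emph{Algebraic and Hermitian K-theory of $\calK$-rings},
Q. J. Math. {\bf 64} (2013), 903--940.

\bibitem{KR} A. S. Kechris and C. Rosendal, \emph{Turbulence, amalgamation, and generic automorphisms of
homogeneous structures}, Proc. London Math. Soc. {\bf 94} (2007), 302--350.

\bibitem{LN} M. Land and T. Nikolaus, \emph{On the relation between K- and L-theory of $C^*$-algebras},
Math. Ann. {\bf 371} (2018), 517--563.

\bibitem{Le} I. J. Leary, \emph{A metric Kan--Thurston theorem}, J. Topol. {\bf 6} (2013), 251--284.

\bibitem{Ma} J. N. Mather, \emph{The vanishing of the homology of certain groups of homeomorphisms},
Topology {\bf 10} (1971), 297--298.

\bibitem{MS24} K. Matsumoto and T. Sogabe, \emph{On the homotopy groups of the automorphism groups of
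Cuntz--Krieger algebras}, arXiv:2404.06115.

\bibitem{MS25} K. Matsumoto and T. Sogabe, \emph{Reciprocal Cuntz--Krieger algebras}, arXiv:2502.18126.

\bibitem{Mc} D. McDuff, \emph{The homology of some groups of diffeomorphisms}, Comment. Math. Helv.
{\bf 55} (1980), 97--129.

\bibitem{Me} R. Meyer, \emph{On the classification of group actions on $C^*$-algebras up to equivariant
KK-equivalence}, Ann. K-Theory {\bf 6} (2021), 157--238.

\bibitem{Mi} J. Milnor, \emph{On the homology of Lie groups made discrete}, Comment. Math. Helv.
{\bf 58} (1983), 72--85.

\bibitem{NR} G. Niblo and L. Reeves, \emph{Groups acting on CAT(0) cube complexes}, Geom. Topol.
{\bf 1} (1997), 1--7.

\bibitem{Ph} N. C. Phillips, \emph{A classification theorem for nuclear purely infinite simple
$C^*$-algebras}, Doc. Math. {\bf 5} (2000), 49--114.

\bibitem{Ro} M. R{\o}rdam, \emph{Classification of nuclear, simple $C^*$-algebras}, Encyclopaedia Math.
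Sci. {\bf 126}, Springer, 2002, 1--145.

\bibitem{Sch} M. Schlichting, \emph{Hermitian K-theory, derived equivalences and Karoubi's fundamental
theorem}, J. Pure Appl. Algebra {\bf 221} (2017), 1729--1844.

\bibitem{So24} T. Sogabe, \emph{The reciprocal Kirchberg algebras}, J. Funct. Anal. (2024).

\bibitem{So26} T. Sogabe, \emph{Homotopy of inner automorphism groups of Cuntz algebras},
arXiv:2607.16755.

\bibitem{SW} A. A. Suslin and M. Wodzicki, \emph{Excision in algebraic K-theory}, Ann. of Math.
{\bf 136} (1992), 51--122.

\bibitem{Sz} G. Szab\'o, \emph{Strongly self-absorbing $C^*$-dynamical systems}, Trans. Amer. Math. Soc.
{\bf 370} (2018), 99--130.

\bibitem{Th} W. Thurston, \emph{Foliations and groups of diffeomorphisms}, Bull. Amer. Math. Soc.
{\bf 80} (1974), 304--307.

\bibitem{We} C. A. Weibel, \emph{The K-book}, Grad. Stud. Math. {\bf 145}, Amer. Math. Soc., 2013.

\bibitem{Zh} S. Zhang, \emph{On the homotopy type of the unitary group and the Grassmann space of purely
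infinite simple $C^*$-algebras}, K-Theory {\bf 24} (2001), 203--225.

\end{thebibliography}

\end{document}
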